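\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\avg}[1]{\left\langle{#1}\right\rangle}

\begin{document}

\title{FINITE-TIME BLOW-UP NEAR EVERY THREE-DIMENSIONAL EULER FLOW}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass{Primary: 35Q31, 76E09; Secondary: 35B44, 76E30}
\keywords{hydrodynamic instability; Euler equations; blow-up; Kelvin wave}

\begin{abstract}
We prove that every smooth solution of the Euler equations on a compact
Riemannian three-manifold, steady or not, can be made to blow up in finite
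time by an arbitrarily small change of its initial velocity in the critical
norm $B^1_{\infty,1}$. No symmetry, genericity, or linear instability is
assumed. The proof stacks short waves along one particle path. An average
over wave directions shows that the stack can always be made to stretch the
fluid further.
\end{abstract}

\maketitle

% ************************************************************************
\section{Introduction and statement of results}
% ************************************************************************

Ideal fluid motion in three dimensions is believed to be unstable as a rule.
Etnyre and Ghrist \cite{EG} proved one precise version of this belief. For a
generic metric on the three-torus, each curl eigenfield of nonzero eigenvalue
has a hyperbolic zero or periodic orbit, and is therefore linearly unstable by
the criterion of Friedlander and Vishik \cite{FV}. That theorem concerns one
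class of steady flows, in generic geometry, and the linearized equation.
Behind it stands a larger question, raised in particular by Yudovich
\cite{Yud}. Does instability belong to all three-dimensional flows, and how far
does it go in the nonlinear equation?

We show that, in the critical phase space for the Euler equations, it belongs
to all flows and goes as far as the breakdown of the solution.

\medskip
{\bf Main Theorem:}
{\em
Let $M$ be a compact oriented Riemannian three-manifold, with or without
boundary. Let $u_0$ be a smooth admissible vector field, $x_0$ an interior
point, and $\eps>0$. There is an admissible field $v_0$ with
$\norm{v_0-u_0}_*<\eps$ whose Euler solution $v$ blows up at a time
\[
T^*\le C\,\frac{\eps+|\curl u_0(x_0)|}{\eps^2},
\]
where $C$ is an absolute constant. The field $v_0$ is smooth away from $x_0$
and agrees with $u_0$ outside the ball of radius $\eps$ about $x_0$.
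}
\medskip

The metric and the boundary are smooth. A field is {\em admissible} if it is
divergence-free and tangent to $\partial M$, and the Euler equations for such
fields are
\begin{equation}\label{eq_euler}
\partial_tu+\nabla_uu=-\nabla p .
\end{equation}
The norm in the theorem is
\begin{equation}\label{eq_norm}
\norm{v}_*:=\inf\Big\{\sum_i\norm{v_i}_{C^0}^{1/2}\norm{v_i}_{C^2}^{1/2}
\;:\;v=\sum_iv_i\Big\}.
\end{equation}
It is a norm for the interpolation space $(C^0,C^2)_{1/2,1}$, which is the
Besov space $B^1_{\infty,1}$ \cite{BeL}. We use only that this space is
complete and that $C^{1,\alpha}\subset B^1_{\infty,1}\subset C^1$ for every
$\alpha>0$. A solution {\em blows up at time} $T^*\in(0,\infty)$ if
\begin{equation}\label{eq_blowup}
v\in C\big([0,T^*);B^1_{\infty,1}\big)
\quad\text{and}\quad
\int_0^{T^*}\norm{\curl v(t)}_{\infty}dt=\infty .
\end{equation}
By the usual energy estimate, $v$ is then the only Lipschitz solution with its
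initial value, and no Lipschitz solution reaches time $T^*$.

The choice of space matters. In $C^1$ and in the borderline Sobolev spaces,
small perturbations lose regularity instantly because the equations are
ill-posed there \cite{BL1,BL2}. In $B^1_{\infty,1}(\R^3)$, and so on the flat
torus, the equations are locally well-posed, with continuous dependence on the
data and with a lifespan of at least $c/\norm{v_0}_*$ \cite{PP,GLY}. Our bound
on $T^*$ is thus of the optimal order at $u_0=0$. In two dimensions, solutions
in this space are global \cite{HK}.

Nonlinear instability theorems for the Euler equations have typically assumed
spectral instability \cite{FSV,LZ} or Lagrangian stretching \cite{Koch} of the
given flow, and have concluded that nearby solutions move away from it.
Singular solutions were constructed by Elgindi \cite{Elg} and by C\'ordoba,
Mart\'inez-Zoroa and Zheng \cite{CMZ} in $C^{1,\alpha}$, and by Chen and Hou
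\cite{CH} from smooth data in the presence of a boundary. For the developments
of 2026, see Alp\"oge, Buckmaster and Coiculescu \cite{ABC} and the references
there. These works treat data more regular than ours, but the data are
specially designed. To our knowledge, the density of blow-up data was not known
in any space in which the equations are well-posed.

We derive the Main Theorem from a sharper statement. Let $\Phi_t$ denote the
particle flow of a solution $u$.

\medskip
{\bf Blow-up Criterion:}
{\em
Let $u$ be a smooth solution on $[0,t_0+2\tau]$, where $t_0\ge0$ and $\tau>0$.
Suppose that some $K\ge1$ satisfies
\begin{equation}\label{eq_crit}
\frac1\tau\int_{t_0}^{t_0+\tau}\norm{D\Phi_t(x_0)}dt\ge K,
\qquad
\frac{\tau K}{(1+\log K)^2}\ge10^7\,\frac{\eps+|\curl u(0,x_0)|}{\eps^2}.
\end{equation}
Then there is a field $v_0$ as in the Main Theorem, for $u_0=u(0)$, with
$T^*\le t_0+2\tau$.
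}
\medskip

Since $D\Phi_t$ preserves volume, $K=1$ is always available, and
(\ref{eq_crit}) then holds for large $\tau$. Hyperbolic orbits, such as those
found in \cite{EG}, give blow-up on the time scale of the linear instability.

\begin{cor}\label{cor_hyp}
Let $u$ be a smooth steady solution with an interior hyperbolic zero or
periodic orbit, of top Lyapunov exponent $\mu>0$. As $\eps\to0$, there are data
within $\eps$ of $u$ in $B^1_{\infty,1}$ that blow up by time
$(2/\mu+o(1))\log(1/\eps)$.
\end{cor}

There is also a generic statement, in which the parameter is the initial
velocity.

\begin{cor}\label{cor_generic}
Let $f:[0,\infty)\to[1,\infty)$ be continuous. On the flat three-torus, for a
residual set of divergence-free data in $B^1_{\infty,1}$, the ratio
$\norm{\curl v(t)}_\infty/f(t)$ is unbounded on the interval of existence.
\end{cor}

The proof has two parts. In Section~\ref{sec_waves} we show that a very short
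wave can be added to any smooth solution, so as to change the velocity gradient
along one particle path by a rank-one matrix. The size of this perturbation in
$B^1_{\infty,1}$ is bounded by a fixed multiple of its initial vorticity,
whatever its frequency. What remains is a problem about paths of $3\times3$
matrices, which we solve in Section~\ref{sec_stretch}. One wave tilts the
vorticity towards a stretched direction. Further waves, with vorticity along
that direction, are amplified by the stretching and use this gain to shear the
transverse plane. This produces a much more strongly stretched direction a
little later. The process repeats, with summable costs and summable times.

The wave equations are those of \cite{CC,FV,LH}. The observation that one such
wave can serve as the background for another appears in \cite{LF,FH}. Building
a singularity from layers, each amplified by the larger ones, is the strategy
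of \cite{CM,CMZ} and, as we understand them, of the constructions of 2026. The
feedback between vorticity and strain across many scales is the one isolated in
\cite{Elg}. The new step is Proposition~\ref{prop_stage}, which sustains this
feedback on an arbitrary background.

Two limitations should be stated. We have no H\"older bound on the vorticity of
our data, since the frequencies are chosen without quantitative control. Also,
the instability is not one of the energy norm: the velocity stays uniformly
close to the unperturbed one while its gradient blows up.

% ************************************************************************
\section{Short waves}
\label{sec_waves}
% ************************************************************************

We first set up the matrix equations, and then show that exact solutions follow
them. Matrices carry the operator norm, and $b\otimes\xi$ is the matrix
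$y\mapsto(\xi\cdot y)b$.

% ------------------------------------------------------------------------
\subsection{Histories}
% ------------------------------------------------------------------------

A {\em history} is a continuous path $A(t)$, $0\le t\le T$, of traceless real
$3\times3$ matrices. Its {\em deformation} $F(t)$ and its {\em vorticity}
$\omega(t)$ are defined by
\[
\dot F=AF,\quad F(0)=I,\qquad (A-A^{T})y=\omega\times y .
\]
Thus $\det F=1$ and $|\omega|\le2\norm A$. We call the history {\em Eulerian}
if $\omega(t)=F(t)\omega(0)$ for all $t$.

Fix an interior point $x_0$ and a positive orthonormal frame there. Given a
smooth solution $u$ on $[0,T]$, parallel transport this frame along the path
$\Phi_t(x_0)$. The matrices of $y\mapsto\nabla_yu$ in these frames form the
{\em history of} $u$. Its deformation is $D\Phi_t(x_0)$ and its vorticity is
$\curl u$ along the path. It is Eulerian, because vorticity is carried by the
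flow.

% ------------------------------------------------------------------------
\subsection{Kelvin waves}
% ------------------------------------------------------------------------

A {\em Kelvin wave} on a history $A$ is a pair of nonzero vectors
$\xi(t),b(t)$ with $\xi\cdot b=0$ that solves
\begin{equation}\label{eq_kelvin}
\dot\xi=-A^T\xi,\qquad
\dot b=-Ab+2\,\frac{\xi\cdot Ab}{|\xi|^2}\,\xi .
\end{equation}
These equations preserve $\xi\cdot b$, and they are linear in $b$. For fixed
initial values, the solution depends continuously on $A$ in the uniform norm.
The matrix $b\otimes\xi$ is traceless and has vorticity $w:=\xi\times b$. We
call $a:=|w|=|\xi||b|$ the {\em strength} of the wave.

\begin{lem}\label{lem_kelvin}
A Kelvin wave satisfies $|\dot a|\le2\norm Aa$ and
$\dot w=Aw+(\omega\cdot\xi)b$.
\end{lem}

\begin{proof}
The first claim follows from $\xi\cdot\dot\xi=-\xi\cdot A\xi$ and
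$b\cdot\dot b=-b\cdot Ab$. For traceless $A$ one has
$A^T\xi\times b+\xi\times A^Tb=-A(\xi\times b)$. Hence
\[
\dot w=-A^T\xi\times b-\xi\times Ab
=Aw-\xi\times(\omega\times b)=Aw+(\omega\cdot\xi)b. \qedhere
\]
\end{proof}

% ------------------------------------------------------------------------
\subsection{The insertion theorem}
% ------------------------------------------------------------------------

We use two standard facts; see \cite[Ch.~17]{Tay}. First, smooth admissible
data have a smooth solution for a short time, and this solution continues as
long as $\int\norm{\curl u}_\infty dt$ stays finite (the criterion of
\cite{BKM}). Second, the $L^2$-orthogonal projection $\Q$ onto gradient fields
annihilates admissible fields and, by elliptic regularity, is bounded on
$W^{m,p}$ for $m\ge0$ and $1<p<\infty$.

\begin{thm}\label{thm_insert}
Let $u$ be a smooth solution on $[0,T]$ with history $A$, and let $(\xi,b)$ be
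a Kelvin wave on $A$ of strength $a$. Let $0<\theta\le1$ and $\delta>0$. There
is a smooth solution $u'=u+W+e$ on $[0,T]$, with $e(0)=0$, such that for all
$t$:
\begin{enumerate}
\item[(i)] $W(t)$ is supported in the ball of radius $\delta$ about
$\Phi_t(x_0)$;
\item[(ii)] $\norm{W(t)}_*\le5a(t)$ and $\norm{\curl W(t)}_\infty\ge a(t)/2$;
\item[(iii)] $\norm{W(t)}_{C^0}+\norm{e(t)}_*\le\delta$;
\item[(iv)] the history $A'$ of $u'$ satisfies
$\norm{A'-A-\theta\,b\otimes\xi}\le\delta$.
\end{enumerate}
\end{thm}

\begin{proof}
{\em Step 1: the wave.}
Write $X(t)=\Phi_t(x_0)$ and $D_t=\partial_t+\nabla_u$. Choose a smooth function
$S$ with $D_tS=0$, $S(0,x_0)=0$ and $\nabla S(0,x_0)=\xi(0)$. Near $x_0$, choose
a field $B(0)$ orthogonal to $\nabla S(0)$ with $B(0,x_0)=b(0)$. Extend it along
particle paths by
\[
D_tB+\nabla_Bu=\rho\,\nabla S,\qquad
\rho:=2\,\frac{\nabla S\cdot\nabla_Bu}{|\nabla S|^2}.
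\]
Along each path, $(\nabla S,B)$ solves (\ref{eq_kelvin}). So
$B\cdot\nabla S=0$, and $(\nabla S,B)=(\xi,b)$ along $X$. Multiply $B$ by a
cutoff that is constant on particle paths, takes values in $[0,1]$, and equals
$1$ along $X$. If the cutoff is narrow enough, then $B(t)$ is supported in the
interior of $M$ and within distance $\delta$ of $X(t)$, and on its support
\[
|B|\le2|b(t)|,\qquad 0<|\nabla S|\le2|\xi(t)| .
\]

Let $k$ be large. Constants below may depend on all the choices made so far,
but not on $k$ or $t$. Put $\psi=kS+\arccos\theta$ and
$Y=B\times\nabla S/|\nabla S|^2$, and define
\[
W:=-k^{-2}\curl(Y\cos\psi)=k^{-1}B\sin\psi-k^{-2}(\curl Y)\cos\psi .
\]
This field is admissible and satisfies (i). Moreover
\begin{equation}\label{eq_gradW}
\nabla W=\cos\psi\;B\otimes\nabla S+O(k^{-1}).
\end{equation}
We have $\norm W_{C^0}\le2|b|k^{-1}+O(k^{-2})$ and
$\norm W_{C^2}\le8|b||\xi|^2k+O(1)$, so (\ref{eq_norm}) gives
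$\norm W_*\le4a+o(1)$. Within distance $O(k^{-1})$ of $X(t)$ there is a point
where $\cos\psi=1$, and there $|\curl W|=a+o(1)$. This proves (ii) for large
$k$.

\smallskip
{\em Step 2: the residual.}
Say that a field is {\em of order} $k^{-2}$ if its $m$th spatial derivatives
are $O(k^{m-2})$ for $m=0,1,2$. Since $D_t\psi=0$, up to terms of order
$k^{-2}$ we have
\[
D_tW+\nabla_Wu=k^{-1}\rho\sin\psi\,\nabla S=-k^{-2}\nabla(\rho\cos\psi).
\]
Since $B\cdot\nabla S=0$, the term $\nabla_WW$ is of order $k^{-2}$. Therefore
$V:=u+W$ satisfies
\[
\partial_tV+\nabla_VV=-\nabla\tilde p+R
\]
with $R$ of order $k^{-2}$. Also $\norm{V}_{C^m}\le Ck^{m-1}$ for $m=1,2,3$.

\smallskip
{\em Step 3: the error.}
Let $u'$ be the smooth solution with $u'(0)=V(0)$, and put $e=u'-V$. The bracket
of two admissible fields is admissible, so $\Q\nabla_{u'}e=\Q\nabla_eu'$. Using
this to eliminate the pressure, we get
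\begin{equation}\label{eq_error}
\partial_te+\nabla_{u'}e=-\nabla_eV-R+\Q\big(2\nabla_eV+\nabla_ee+R\big).
\end{equation}
We estimate $e$ in the norm
\[
\norm e_{(k)}:=\sum_{m=0}^2k^{-m}\norm{\nabla^me}_{L^6},
\]
in which $\Q$ is bounded uniformly for $k\ge1$. By Step 2,
$\norm R_{(k)}\le Ck^{-2}$ and $\norm{\nabla_eV}_{(k)}\le C\norm e_{(k)}$.

Next, $\Q\nabla_ee=\nabla q$, where
\[
\Delta q=\operatorname{tr}\big((\nabla e)^2\big)+\operatorname{Ric}(e,e),\qquad
\partial_\nu q=-e\cdot\nabla_e\nu\ \text{ on }\partial M,
\]
and $\nu$ is the unit normal. Elliptic estimates give
$\norm{\Q\nabla_ee}_{W^{m,6}}\le C\norm e_{C^1}\norm e_{W^{m,6}}$ for $m=1,2$.
For $m=0$ the same bound follows from the boundedness of $\Q$.

Now apply $\nabla^m$ to (\ref{eq_error}), for $m\le2$. Commuting $\nabla^m$
with $\nabla_{u'}$ produces terms bounded pointwise by
$C\norm{u'}_{C^1}\sum_{i\le m}|\nabla^ie|$. When $m=2$ it also produces a term
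bounded by
\[
C|\nabla^2u'||\nabla e|\le C\big(k+|\nabla^2e|\big)|\nabla e| .
\]
Transport by $u'$ preserves $L^6$ norms. Hence, as long as
$\norm e_{C^1}\le1$,
\[
\frac d{dt}\norm e_{(k)}\le C\norm e_{(k)}+Ck^{-2},
\qquad\text{and so}\qquad\norm e_{(k)}\le Ck^{-2}.
\]
In particular $\norm e_{L^6}\le Ck^{-2}$ and $\norm e_{W^{2,6}}\le C$. The
Gagliardo--Nirenberg inequality, the embedding $W^{2,6}\subset C^{1,1/2}$, and
interpolation give
\begin{equation}\label{eq_small}
\norm e_{C^0}\le Ck^{-3/2},\qquad\norm e_{C^{1,1/4}}\le Ck^{-1/4}.
\end{equation}
For large $k$, the condition $\norm e_{C^1}\le1$ therefore persists. So $u'$
exists on all of $[0,T]$, and (iii) holds.

\smallskip
{\em Step 4: the new history.}
Let $X'$ be the particle path of $u'$ from $x_0$. As $k\to\infty$, $u'\to u$
uniformly. So $X'\to X$ in $C^1$, and the parallel frames converge. By
(\ref{eq_small}),
\[
\frac d{dt}\psi(t,X'(t))=k\,(W+e)\cdot\nabla S=O(k^{-1/2}).
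\]
Thus $\cos\psi\to\theta$ uniformly along $X'$. Now (iv) follows from
(\ref{eq_gradW}) and (\ref{eq_small}).
\end{proof}

The parameter $\theta$ lets a wave have much more vorticity than it contributes
along the central path. We will use this to show that the vorticity itself, and
not only the gradient, blows up.

% ************************************************************************
\section{Lagrangian stretching}
\label{sec_stretch}
% ************************************************************************

The first two subsections concern matrices only.

% ------------------------------------------------------------------------
\subsection{Moves}
% ------------------------------------------------------------------------

Let $A$ be an Eulerian history. Choose a vector $w_0\ne0$, and a vector
$\xi_0\neq0$ orthogonal to both $w_0$ and $\omega(0)$. Let $(\xi,b)$ be the
Kelvin wave with $\xi(0)=\xi_0$ and $w(0)=w_0$. Replacing $A$ by
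$A':=A+b\otimes\xi$ will be called a {\em move}, of {\em cost} $|w_0|$.

\begin{lem}\label{lem_move}
In a move, $\xi=F^{-T}\xi_0$, $w=Fw_0$, and $b=w\times\xi/|\xi|^2$. The history
$A'$ is Eulerian, its initial vorticity is $\omega(0)+w_0$, and its deformation
is
\begin{equation}\label{eq_shear}
F'(t)y=F(t)\big(y+(\xi_0\cdot y)\,\zeta(t)\big),\qquad
\zeta(t):=\int_0^tF(s)^{-1}b(s)\,ds .
\end{equation}
In particular $F'y=Fy$ whenever $y\perp\xi_0$.
\end{lem}

\begin{proof}
The formula for $\xi$ follows from (\ref{eq_kelvin}). It gives
$\omega\cdot\xi=\omega(0)\cdot\xi_0=0$, so $w=Fw_0$ by Lemma~\ref{lem_kelvin}.
The formula for $b$ holds because $b\perp\xi$.

Define $F'$ by (\ref{eq_shear}). Since $\xi_0\cdot F^{-1}b=\xi\cdot b=0$, we
have $\xi_0\cdot\zeta=0$ and $\xi\cdot F'y=\xi_0\cdot y$. Hence
$\dot F'y=AF'y+(\xi_0\cdot y)b=A'F'y$, as required. Finally, the vorticity of
$A'$ is $\omega+w=F(\omega(0)+w_0)$. This equals $F'(\omega(0)+w_0)$, because
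$\omega(0)+w_0\perp\xi_0$.
\end{proof}

% ------------------------------------------------------------------------
\subsection{Amplification}
% ------------------------------------------------------------------------

Write $\avg{\,\cdot\,}_J$ for the time average over an interval $J$. The next
result says that stretching by $K$ on one interval buys stretching by $K'$ on a
later one, at a price only logarithmic in $K'$.

\begin{prop}\label{prop_stage}
Let $A$ be an Eulerian history, and let $J,J'\subset[0,T]$ be intervals with $J$
to the left of $J'$. Let $c>0$, $\Omega\ge|\omega(0)|+c$ and $K,K'\ge1$, and put
$L=1+3\log K'$. Suppose that $\avg{\norm F}_J\ge K$. Then some sequence of at
least one and at most $L+1$ moves, of total cost at most
\[
c+\frac{9\,\Omega L^2}{c\,|J|\,K},
\]
turns $A$ into a history with $\avg{\norm F}_{J'}>K'$.
\end{prop}

\begin{proof}
{\em Step 1: tilting the vorticity.}
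Some standard basis vector $y$ satisfies $\int_J|Fy|\,dt\ge|J|K/3$. By the
triangle inequality, one of the two vectors $z=\omega(0)\pm cy$ satisfies
$\int_J|Fz|\,dt\ge c|J|K/3$. Make the move with the corresponding $w_0=\pm cy$
and with any $\xi_0$ orthogonal to $y$ and $\omega(0)$. This move costs $c$,
leaves $Fz$ unchanged, and makes $z$ the initial vorticity. Put
\begin{equation}\label{eq_Lambda}
n:=\frac z{|z|},\qquad\lambda(t):=|F(t)n|,\qquad
\Lambda:=\int_J\lambda\,dt\ge\frac{c|J|K}{3\Omega}.
\end{equation}

All further moves will have $w_0$ parallel to $n$ and $\xi_0\perp n$. They keep
the initial vorticity parallel to $n$, so each one is allowed. They do not
change $Fn$, $\lambda$ or $\Lambda$.

\smallskip
{\em Step 2: shearing the transverse plane.}
Let $F$ be the current deformation. For $y\in\R^3$, let $|y|_t$ be the length of
the component of $F(t)y$ orthogonal to $F(t)n$. This vanishes on $n$ and is a
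Euclidean norm on the plane $E=n^\perp$. Since $\det F=1$, its unit ball in $E$
has area $\pi\lambda(t)$. Let $\ell$ range over the unit circle of $E$, with
normalized measure $d\ell$, and write $\ell^\perp=n\times\ell$. Computing the
area in polar coordinates, and bounding a determinant by a product of lengths,
we find
\begin{equation}\label{eq_area}
\int|\ell|_t^{-2}\,d\ell=\lambda(t),\qquad
|\ell|_t\,|\ell^\perp|_t\ge\frac1{\lambda(t)} .
\end{equation}

Set $\kappa=3L/\Lambda$, and consider the two moves with $\xi_0=\ell^\perp$ and
$w_0=\pm\kappa n$. Here $\xi=Fn\times F\ell$, so $|\xi|=\lambda|\ell|_t$. By
Lemma~\ref{lem_move},
\[
b=\pm\kappa\,\frac{Fn\times(Fn\times F\ell)}{\lambda^2|\ell|_t^2},
\qquad\text{so}\qquad
F^{-1}b\equiv\mp\kappa\,|\ell|_t^{-2}\,\ell\pmod n .
\]
By (\ref{eq_shear}), the new value of $|\ell^\perp|_t$ is
\[
\Big|\,\ell^\perp\mp\kappa\Big(\int_0^t|\ell|_s^{-2}ds\Big)\ell\,\Big|_t .
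\]
For $t\in J'$, the mean of these two values is at least $D(\ell)\,|\ell|_t$,
where
\[
D(\ell):=\kappa\int_J|\ell|_s^{-2}ds,\qquad
\int D(\ell)\,d\ell=\kappa\Lambda=3L .
\]
The last equality follows from (\ref{eq_area}).

Define a norm on $E$ by $N(y)=\avg{|y|_t}_{J'}$, and let $N_*$ be its maximum on
the unit circle. We have shown that, for each $\ell$, one of the two moves makes
the new value of $N_*$ at least $D(\ell)N(\ell)$.

\smallskip
{\em Step 3: choosing the direction.}
Suppose that the goal has not yet been reached, so that
$\avg{\norm F}_{J'}\le K'$. Then $N_*\le K'$ and $\avg\lambda_{J'}\le K'$. By
(\ref{eq_area}) and the inequalities of Cauchy--Schwarz and Jensen,
\[
N(\ell)N(\ell^\perp)\ge\big\langle\lambda^{-1/2}\big\rangle_{J'}^2\ge\frac1{K'} .
\]
Consequently
\begin{equation}\label{eq_range}
(K')^{-1/2}\le N_*\le K',\qquad N(\ell)\ge(K')^{-2}\ge(K')^{-3}N_* .
\end{equation}

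Let $\ell_*$ be a unit vector with $N(\ell_*)=N_*$. There is a linear functional
that is bounded by $N$ and equals $N_*$ at $\ell_*$. Its Euclidean norm is at
most $N_*$, so it must be $y\mapsto N_*\,\ell_*\cdot y$. Thus
$N(\ell)\ge N_*|\ell\cdot\ell_*|$. Combining this with (\ref{eq_range}) and
$\sin s\ge2s/\pi$, we obtain
\[
\int\frac{d\ell}{N(\ell)}
\le\frac1{N_*}\cdot\frac2\pi\int_0^{\pi/2}
\min\Big((K')^3,\frac\pi{2s}\Big)ds=\frac L{N_*}.
\]
It follows that
\[
3L=\int D(\ell)\,d\ell\le\frac L{N_*}\,\max_\ell D(\ell)N(\ell).
\]
So some move of cost $\kappa$ multiplies $N_*$ by at least $3$.

\smallskip
{\em Step 4: counting.}
Repeat Step 3 for as long as $\avg{\norm F}_{J'}\le K'$. While this holds, $N_*$
stays in the range given by (\ref{eq_range}). So the process stops after at most
$1+\frac32\log K'\le L$ moves. These cost at most $L\kappa=3L^2/\Lambda$ in
total, and (\ref{eq_Lambda}) completes the proof.
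\end{proof}

% ------------------------------------------------------------------------
\subsection{Proof of main theorem}
% ------------------------------------------------------------------------

\begin{proof}[Proof of the Blow-up Criterion]
Put $T=t_0+2\tau$, $\eta=\eps/25$ and $\Omega=\eps+|\curl u(0,x_0)|$. Divide
$[t_0,T)$ into consecutive intervals $J_0,J_1,\dots$ with $|J_n|=2^{-n}\tau$.
Set
\[
K_n=64^nK,\qquad c_n=4^{-n}\eta,\qquad L_n=1+3\log K_{n+1}.
\]
We have $L_n\le16(n+1)(1+\log K)$ and $(n+1)^22^{-n}\le9/4$. Hence the second
inequality in (\ref{eq_crit}) gives
\begin{equation}\label{eq_budget}
\frac{9\,\Omega L_n^2}{c_n|J_n|K_n}
=c_n\,\frac{9\,\Omega L_n^2}{2^n\eta^2\tau K}\le c_n .
\end{equation}

\smallskip
{\em Step 1: the construction.}
We construct smooth solutions $u^0=u$ and $u^j=u^{j-1}+W_j+e_j$ on $[0,T]$. Each
comes from Theorem~\ref{thm_insert}, with a wave of strength $a_j$ and
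parameters $\theta_j,\delta_j$. Let $A_j$, $F_j$, $\omega_j$ denote the history,
deformation and vorticity of $u^j$. The insertions are grouped into stages
$n=0,1,\dots$. At the start of stage $n$, the current solution $u^j$ will
satisfy
\begin{equation}\label{eq_induct}
\avg{\norm{F_j}}_{J_n}\ge K_n,\qquad|\omega_j(0)|+c_n\le\Omega .
\end{equation}
For $n=0$ this follows from (\ref{eq_crit}).

Apply Proposition~\ref{prop_stage} to $A_j$, with $J=J_n$, $J'=J_{n+1}$,
$c=c_n$, and $K_n,K_{n+1}$ in place of $K,K'$. By (\ref{eq_budget}), it gives a
list of at most $L_n+1$ moves of total cost at most $2c_n$. For each move in
turn, with initial values $(\xi_0,b_0)$, apply Theorem~\ref{thm_insert} to the
latest solution. Use $\theta=2^{-n}$ and the Kelvin wave with initial values
$(\xi_0,2^nb_0)$.

The list is finite, and Kelvin waves depend continuously on the history. So, if
the $\delta$'s of this stage are small enough, the final history is uniformly as
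close as we like to the one produced by the moves. The conclusion of the
proposition is a strict inequality. Hence the first part of (\ref{eq_induct})
holds for $n+1$. Summing over the stages, we get
\begin{equation}\label{eq_sums}
\sum_ja_j(0)\le\sum_n2^n\cdot2c_n=4\eta,\qquad
\sum_j\theta_j\le\sum_n2^{-n}(L_n+1)<\infty .
\end{equation}

We impose two more smallness conditions on the $\delta_j$. The first is
$\sum\delta_j\le\eta$. By (iv) it gives
$|\omega_j(0)|\le|\omega_0(0)|+6\eta$, and so the second part of
(\ref{eq_induct}) holds at every stage. For the other condition, choose $r_j>0$
such that $|\curl u^j(t)|$ oscillates by at most $1$ on every ball of radius
$r_j$, for all $t$. We require, for all $i>j\ge0$, that
\begin{equation}\label{eq_balls}
\text{every $\delta_i$-ball has less than $2^{-i}$ times the volume of any
$r_j$-ball.}
\end{equation}
This places finitely many restrictions on each $\delta_i$.

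Define $v_0=u(0)+\sum_jW_j(0)$. By (ii) and (\ref{eq_sums}), this field is
admissible and $\norm{v_0-u(0)}_*\le20\eta<\eps$. By (i), it is smooth away from
$x_0$ and equals $u(0)$ outside the ball of radius $\eps$.

\smallskip
{\em Step 2: the lifespan.}
Let $\sigma_j(t)=\sum_{i\le j}\theta_ia_i(t)$ and
$\sigma(t)=\lim_j\sigma_j(t)\in[0,\infty]$. By (iv),
\begin{equation}\label{eq_Abound}
\norm{A_j(t)}\le C_1+\sigma_j(t),\qquad C_1:=\eta+\max_t\norm{A_0(t)} .
\end{equation}
Lemma~\ref{lem_kelvin} now gives
\begin{equation}\label{eq_riccati}
\dot\sigma_j\le2(C_1+\sigma_j)\sigma_j,\qquad
a_j(t)\le a_j(0)\exp\Big(2C_1T+2\int_0^t\sigma\Big).
\end{equation}
By the first inequality, if $t<T$ and $\sigma(t)<\infty$, then $\sigma$ is
bounded on some interval $[t,t+h]$ with $h>0$. Since $\sigma(0)<\infty$, the
time
\[
T^*:=\sup\Big\{t\in[0,T]:\int_0^t\sigma<\infty\Big\}
\]
is positive. We claim that
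\begin{equation}\label{eq_diverge}
\int_0^{T^*}\sigma\,dt=\infty .
\end{equation}
Suppose not. Then $\sigma(T^*)<\infty$, by the second inequality in
(\ref{eq_riccati}). This forces $T^*=T$, since otherwise the integral would stay
finite beyond $T^*$. By (\ref{eq_Abound}), the deformations $F_j$ are then
bounded on $[0,T]$ uniformly in $j$. This contradicts (\ref{eq_induct}), because
$K_n\to\infty$.

For $t<T^*$, the estimates (ii), (iii), (\ref{eq_sums}) and (\ref{eq_riccati})
show that $\sum_j\sup_{[0,t]}\norm{W_j+e_j}_*<\infty$. So $u^j$ converges in
$C([0,t];B^1_{\infty,1})$ to an admissible field $v$ with $v(0)=v_0$. The
convergence holds in $C^1$. We may therefore pass to the limit in
$\partial_tu^j=-(I-\Q)\nabla_{u^j}u^j$, and $v$ solves (\ref{eq_euler}) on
$[0,T^*)$.

\smallskip
{\em Step 3: the vorticity.}
Fix $t<T^*$ and $j\ge0$. Consider the ball of radius $r_j$ about a maximum point
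of $|\curl u^j(t)|$. By (i) and (\ref{eq_balls}), it contains a point outside
the supports of all the $W_i(t)$ with $i>j$. At that point
$\curl v=\curl u^j+\sum_{i>j}\curl e_i$. So, by (iii),
\[
\norm{\curl u^j(t)}_\infty\le\norm{\curl v(t)}_\infty+C,
\]
with $C$ independent of $j$ and $t$. Since $W_j=u^j-u^{j-1}-e_j$, the lower
bound in (ii) gives
\[
a_j(t)\le4\norm{\curl v(t)}_\infty+C\qquad(j\ge1).
\]
Multiply by $\theta_j$ and sum, using (\ref{eq_sums}). The result is
$\sigma(t)\le C(1+\norm{\curl v(t)}_\infty)$. Together with (\ref{eq_diverge}),
this proves (\ref{eq_blowup}).
\end{proof}

\begin{proof}[Proof of the Main Theorem]
Let $\tau=10^7(\eps+|\curl u_0(x_0)|)/\eps^2$. If the smooth solution starting
at $u_0$ does not exist on $[0,2\tau]$, then it blows up by time $2\tau$, by the
continuation criterion, and we take $v_0=u_0$. Otherwise apply the Blow-up
Criterion with $t_0=0$ and $K=1$.
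\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_hyp}]
For $x_0$ on the orbit, $\norm{D\Phi_t(x_0)}\ge ce^{\mu t}$ for some $c>0$. Take
$\tau=1$ and $K=ce^{\mu t_0}$. Then (\ref{eq_crit}) holds for some
$t_0=(2/\mu+o(1))\log(1/\eps)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor_generic}]
Let $O_m$ be the set of data whose solution satisfies
$\norm{\curl v(t)}_\infty>mf(t)$ at some time of its existence. It is open, by
continuous dependence \cite{GLY}. It contains every datum that blows up. Smooth
divergence-free fields are dense, so $O_m$ is dense by the Main Theorem. The set
$\bigcap_mO_m$ is the required residual set.
\end{proof}

% ************************************************************************
\section{Conclusions and questions}
% ************************************************************************

The argument also says something about smooth solutions. Each $u^j$ is smooth on
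the whole interval $[0,T]$ and starts within $\eps$ of $u(0)$ in
$B^1_{\infty,1}$. By Fatou's lemma,
$\int_0^T\norm{\curl u^j}_\infty dt\to\infty$. Thus smooth perturbations of size
$\eps$ produce arbitrarily large vorticity, within a time that does not depend
on how large.

By (iii), the $\delta_j$ can be chosen so that $v$ stays as close to $u$ in the
uniform norm as we please. This is why the theorem can hold even for flows that
are stable in energy. If $u$ is a Killing field, then for every Lipschitz
solution $v$,
\[
\frac d{dt}\norm{v-u}_{L^2}^2=-2\int_M(v-u)\cdot\nabla_{v-u}u=0,
\]
and the same identity holds for the linearized equation. So the Hopf flow on the
round sphere, about which \cite{EG} asks, is stable in the energy norm. It is
nevertheless a limit of data that blow up.

We used the critical norm to separate the frequencies of successive waves at no
cost. In a H\"older norm this separation must be paid for, and the constants in
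Theorem~\ref{thm_insert} grow too quickly for our method to do so.

\begin{quest}
Are blow-up data dense in $C^{1,\alpha}$ for some $\alpha>0$? Do they accumulate
in $C^\infty$ at a generic curl eigenfield?
\end{quest}

\begin{quest}
Is a steady flow with a hyperbolic orbit always nonlinearly unstable in the
energy norm, within the class of smooth solutions?
\end{quest}

% ************************************************************************
\end{document}
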